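\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{Minimax Estimation of the Volume of a Manifold with Positive Reach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how accurately the volume of a closed $k$-dimensional submanifold of a Euclidean space can be estimated from $n$ points drawn uniformly from it, when only its reach and diameter are controlled. The minimax rate is $n^{-5/2}$ for curves, $n^{-7/5}$ for surfaces, and $n^{-4(k+2)/(k(k+4))}$ for $k\ge3$. The upper and lower bounds match up to constants in every dimension and codimension. Our estimator corrects the volume of a fitted manifold using unusually close pairs of points or, for curves and surfaces, nearly aligned triples. If the sampling density is only known to be bounded above and below, the minimax exponent drops to $2/k$, that of the uncorrected fit.
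\end{abstract}

\section{Introduction}

Let $\cX_n=\{X_1,\dots,X_n\}$ be an IID sample from the uniform distribution on an unknown $k$-dimensional submanifold $M\subset\R^d$, where $1\le k<d$. We want to estimate $\mu(M)$, where $\mu$ is the $k$-dimensional Hausdorff measure: the length of a curve, the area of a surface, and so on.

For a domain $S$ of full dimension whose boundary has positive reach, Arias-Castro, Pateiro-L\'opez and Rodr\'iguez-Casal \cite{APR} showed that the minimax rate for the volume is $n^{-(d+3)/(2d+2)}$, and they asked for comparable results on the perimeter. Here we solve the volume problem for sets of lower dimension, under the same kind of assumption. The case $M=\partial S$ is the estimation of the perimeter from points on the boundary.

\begin{Def}
A closed set has reach at least $r$ if every point at distance less than $r$ from it has a unique nearest point in it \cite{Fed}. We let $\cM=\cM_{k,d}(r,\delta)$ be the class of smooth, compact, connected $k$-dimensional submanifolds of $\R^d$ without boundary, with reach at least $r$ and diameter at most $\delta$.
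\end{Def}

The reach bounds the curvature. No bound on higher derivatives is assumed. Our results are stated in terms of the exponents
\begin{equation}\label{gamma}
\gamma_1=\frac52,\qquad \gamma_2=\frac75,\qquad \gamma_k=\frac{4(k+2)}{k(k+4)}\quad(k\ge3).
\end{equation}
Throughout, $h=n^{-1/k}$ is the typical spacing of the sample. The constants $c,C>0$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $(k,d,r,\delta)$ unless we say otherwise.

\subsection{Lower bound}

\begin{thm}\label{thm:lower}
Assume $\delta>2r$. For all $n\ge1$,
\[
\inf_\varphi\sup_{M\in\cM}\E_M\big[|\varphi(\cX_n)-\mu(M)|\big]\ge c\,n^{-\gamma_k},
\]
the infimum being over all estimators. The bound persists if $M$ is known to be the boundary of a convex body in $\R^{k+1}$.
\end{thm}

In \cite{APR}, the optimal error is the plug-in error divided by the square root of the number of informative points. By analogy one would expect the rate $n^{-1/2-2/k}$ here. Theorem~\ref{thm:lower} rules this out for every $k\ge2$.

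\subsection{Our estimator}

Let $\eps=n^{-\gamma_k/2}$, so that $h^2\le\eps\le h$. Split the sample into two halves $\cX'$ and $\cX''$.
\begin{enumerate}
\item Fit a manifold $\hat M\in\cM$ that passes within $h^2$ of every point of $\cX'$. (For measurability, take the first such member of a fixed sequence that is dense in $\cM$ for the Hausdorff distance.)
\item For $X_i\in\cX''$, let $Y_i$ be the nearest point of $\hat M$, and let $W_i=X_i-Y_i$ be the residual.
\item Let $\hat L$ be the average of $\ip{H(Y_i)}{W_i}$, where $H$ is the trace of the second fundamental form of $\hat M$.
\item Compute an estimate $\hat Q$ of the mean squared slope of the residuals. For $k\ge3$ it is a weighted sum of squared difference quotients over pairs at distance about $\eps$. For $k\le2$ it also uses nearly aligned triples. The formulas are \eqref{Qhat3} and \eqref{Qhat2}.
\item Return
\begin{equation}\label{Vhat}
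\hat V=\mu(\hat M)\Big(1-\hat L+\frac k2\,\hat Q\Big),
\end{equation}
truncated to $[0,\sup_{\cM}\mu]$. If one of the steps is undefined, return $0$.
\end{enumerate}

\begin{thm}\label{thm:upper}
For all $n\ge1$, the estimator \eqref{Vhat} satisfies $\sup_{M\in\cM}\E_M\big[|\hat V-\mu(M)|\big]\le C\,n^{-\gamma_k}$.
\end{thm}

Thus $n^{-\gamma_k}$ is the minimax rate. It is faster than $n^{-1/2}$ exactly when $k\le6$.

The exponents can be understood as follows. Relative to $\hat M$, the true manifold has height about $h^2$ and slope about $h$. Wrinkles of width $\eps$ can add $\eps^2$ to the volume, and they are felt only by the $n^2\eps^k$ pairs of points at distance of order $\eps$. These pairs measure the mean squared slope with an error $h^2(n^2\eps^k)^{-1/2}$. Equating this with $\eps^2$ gives $\gamma_k$ for $k\ge3$. When $k\le2$, enough of the pairs have a third point nearly on their line. That point can be used to cancel the large slope $h$, which improves the rate.

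Like the correction in \cite{APR}, ours uses the uniformity of the sample. This cannot be avoided.

\begin{thm}\label{thm:density}
Fix $b>1$, and suppose the sample has an unknown density $f$ on $M\in\cM$ with $\sup f\le b\inf f$. Then $\E_{M,f}\big[|\mu(\hat M)-\mu(M)|\big]\le C n^{-2/k}$. If $\delta>2r$, then for every $\eta>0$,
\[
\inf_\varphi\sup_{M,f}\E_{M,f}\big[|\varphi(\cX_n)-\mu(M)|\big]\ge c\,n^{-2/k-\eta}.
\]
Here $C$ may also depend on $b$, and $c$ on $(b,\eta)$.
\end{thm}

\subsection{Related work}

For sets of full dimension, optimal volume estimators are due to Gayraud \cite{Gay}, Baldin and Reiss \cite{BR}, and \cite{APR}. We borrow from \cite{Gay,APR} the plan of fitting a set to half of the sample and correcting its volume with the other half. The perimeter of a domain has been estimated from points off the boundary in \cite{CFR,AR,ACF}.

In manifold estimation, minimax rates have been studied for the manifold itself \cite{GPVW,KZ}, its tangent spaces and curvature \cite{AL}, and the sampling measure \cite{Div}. In our class the optimal Hausdorff error is $(\log n/n)^{2/k}$, and our first step is essentially the estimator of \cite{GPVW}. Consistent estimators of the Minkowski content of a lower-dimensional support appear in \cite{ACC}, and Divol \cite{Div} estimates the volume measure through a reconstructed manifold. For points on the boundary of a smooth convex body, the surface area of the convex hull has a bias of exact order $n^{-2/k}$ \cite{Rei}. One can also estimate the constant density $1/\mu(M)$ by counting close pairs, with the statistics studied in \cite{HA}; balancing their bias and variance gives $n^{-4/(k+4)}$. The exponent $\gamma_k$ exceeds both $2/k$ and $4/(k+4)$ for every $k$. We are not aware of an earlier determination of the minimax rate for $\mu(M)$, for any $k$. The deterministic problem, in which one chooses where to evaluate a parametrization, is studied in \cite{WW}.

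Several ideas in the proofs have precedents. Integrals of squared derivatives are a classical source of nonstandard rates \cite{BiR}, and close pairs of design points govern variance estimation in regression \cite{SGWH}. Eldan \cite{Eld} hid the volume of a convex body of high dimension by building two random bodies whose one-point intensities are nearly proportional. Our lower bound follows that principle with a different construction. Theorem~\ref{thm:density} uses moment matching, as in the estimation of a support size \cite{WY}.

\subsection{Content}

Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, Theorem~\ref{thm:upper} in Section~\ref{sec:upper}, and Theorem~\ref{thm:density} in Section~\ref{sec:density}. Section~\ref{sec:discussion} lists limitations and open problems, and the Appendix contains the proofs of three lemmas. The minimax risk is bounded and nonincreasing in $n$, and $\hat V$ is bounded, so we assume from now on that $n$ is large.

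\section{Minimax lower bound}\label{sec:lower}

We may take $d=k+1$ and, after rescaling, $r<1$ and $\delta>2$. Let $\Sph$ be the unit sphere. All our manifolds are radial graphs
\[
M=\{(1+y(x))x:\ x\in\Sph\}
\]
with $y=o(1)$ and with principal curvatures $1+O(A)+o(1)$, where $A$ is a small constant. By Blaschke's rolling theorem (see \cite{Wal}), a closed hypersurface with principal curvatures in $(0,1/r)$ bounds a convex body and has reach at least $r$. We fix $A$ small enough that all these graphs belong to $\cM$.

Let $J(x)$ be the area element of $M$ over $\Sph$, and let $V=\mu(M)$. A uniform sample from $M$ amounts to IID directions $x_1,\dots,x_n$ with density $J/V$, together with the heights $y(x_j)$. Given a distribution $\Pi$ for $M$, we use as prior the tilted distribution $d\Pi^*\propto V^n d\Pi$. Under it, the joint law of $M$ and the directions is proportional to
\begin{equation}\label{joint}
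\prod_{j=1}^nJ(x_j)\;\Pi(dM)\,dx_1\cdots dx_n .
\end{equation}

\subsection{Curves}\label{sec:curves}

The following family makes sense for every $k$. Take $N$ disjoint congruent caps of radius $\ell\asymp N^{-1/k}$ on $\Sph$. For $\omega\in\{0,1\}^N$, raise the $i$th cap by a fixed smooth nonnegative bump of height $A\ell^2$ if $\omega_i=1$, and leave it unchanged otherwise. Since $J\ge1+ky$,
\begin{equation}\label{caps}
V=\mu(\Sph)+v_N\sum_i\omega_i,\qquad v_N\ge cN^{-1-2/k}.
\end{equation}
Now let $k=1$ and $N=2n$, and let $\omega$ be uniform under $\Pi$. At least $n$ caps contain no direction $x_j$. By \eqref{joint}, their labels are a posteriori independent fair bits, independent of the other labels. The posterior risk of any estimator is therefore at least $cv_N\sqrt n\ge cn^{-5/2}$. This proves Theorem~\ref{thm:lower} for $k=1$.

\subsection{Two random hypersurfaces}

For the rest of this section $k\ge2$. Let $m=\min(4,2k-1)$, and in this section define $\eps$ by
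\begin{equation}\label{eps}
n^2\eps^k(\eps/h)^m=\eta_0 ,
\end{equation}
where $\eta_0\in(0,1)$ is a small constant chosen at the end. The constants $c,C$ do not depend on it. Then $\eps^2=\eta_0^{2/(k+m)}n^{-\gamma_k}$, and
\begin{equation}\label{orders}
h^2\ll\eps\ll h,\qquad n(\eps/h)^4\to\infty .
\end{equation}
Our hypersurfaces have two layers. A fine layer creates the difference in volume. A coarse layer, common to both hypotheses, hides it from close pairs.

\paragraph{The coarse layer.}
Let $\cR$ be the set of scales $R=2^{-j}h$, $j\ge0$, with $R\ge24\eps$. With $\beta=1/(4k)$, put
\[
\sigma(R)=R\big[(R/h)^\beta+(\eps/R)^\beta\big].
\]
This function is increasing, $\sigma(R)\le2R$ on $\cR$, and $\sum_{R\in\cR}\sigma(R)/R\le C$. Let $\mathcal Z_R$ be a maximal $R$-separated subset of $\Sph$. Fix a smooth function $\chi$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$, and set
\begin{equation}\label{coarse}
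g(x)=A\sum_{R\in\cR}\sum_{z\in\mathcal Z_R}\sigma(R)\,\chi\Big(\frac{|x-z|}R\Big)\Big(R\,\theta^0_{R,z}+\ip{\theta'_{R,z}}{x-z}\Big).
\end{equation}
The coefficients $\theta_{R,z}=(\theta^0_{R,z},\theta'_{R,z})\in\R^{k+2}$ are IID with density $p(t)\propto(1-|t|^2)_+^4$. We have $|g|\le CAh^2$, $|\nabla g|\le CAh$ and $\|\nabla^2g\|\le CA$. Let $\Phi$ be the signed distance, positive outside, to the radial graph of $g$. It is smooth on the shell $\{1/2\le|z|\le3/2\}$, where $|\nabla\Phi|=1$ and $\nabla\Phi(z)=z/|z|+O(h)$.

\paragraph{The fine layer.}
The next lemma is proved in the Appendix.

\begin{lem}\label{lem:fine}
There are smooth random fields $\xi_0,\xi_1$ on $\R^{k+1}$, numbers $c_0,c_1\in[1,1+C\eps^2]$ with $c_1-c_0\ge c\eps^2$, and a probability measure $\varpi$ on $\R$, such that for $i=0,1$:
\begin{enumerate}
\item[(i)] the law of $\xi_i$ is invariant under rigid motions, and the restrictions of $\xi_i$ to sets at mutual distances greater than $12\eps$ are independent;
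\item[(ii)] $|\xi_i|\le A\eps^2$, $|\nabla\xi_i|\le CA\eps$ and $\|\nabla^2\xi_i\|\le CA$;
\item[(iii)] $\E\big[|e-\nabla\xi_i(0)|\,;\ \xi_i(0)\in B\big]=c_i\,\varpi(B)$ for every unit vector $e$ and Borel set $B$.
\end{enumerate}
\end{lem}

Take $\xi=\xi_i$ independent of the coefficients $\theta$, and let $\Pi_i$ be the law of the zero set $M$ of $F=\Phi-\xi$ in the shell. On the ray through $x\in\Sph$ we have $\nabla F=x+O(h)$. So $M$ is a radial graph, with
\begin{equation}\label{J}
y(x)=g(x)+u(x),\qquad |u|\le C\eps^2,\qquad J(x)=(1+y)^k\frac{|\nabla F|}{\ip x{\nabla F}}=1+O(h^2).
\end{equation}
Its principal curvatures are $1+O(A)+o(1)$, as required. The pair $(y(x),J(x))$ depends only on the values of $g$ within distance $\eps$ of $x$, and on $\xi$ and $\nabla\xi$ along the ray through $x$ in the shell. By (i), given $\theta$, groups of directions at mutual distances greater than $24\eps$ yield independent values of $(y,J)$.

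The reason for using the signed distance is that a single point then carries no information at all.

\begin{lem}\label{lem:one}
For every $\theta$ and $x$, the measure $B\mapsto c_i^{-1}\E_i[J(x);\,y(x)\in B\mid\theta]$ is the same for $i=0$ and $i=1$.
\end{lem}

\begin{proof}
This is the Kac--Rice computation. Let $\psi$ be continuous and let $\varrho_s$ be a continuous probability density supported on $[-s,s]$. Write $z_t=(1+t)x$. Taking $F(z_t)$ as the variable of integration, we see from \eqref{J} that
\[
\int_{-1/2}^{1/2}\psi(t)(1+t)^k\varrho_s(F(z_t))\,|\nabla F(z_t)|\,dt\longrightarrow\psi(y(x))J(x)
\]
boundedly as $s\to0$. Because $\nabla\Phi$ is a unit vector, (i) and (iii) show that the expectation of the left side is $c_i\int\psi(t)(1+t)^k(\varrho_s*\varpi)(\Phi(z_t))\,dt$.
\end{proof}

In particular, the mean of $V$ under $\Pi_i$ is $c_i\bar V$, where $\bar V\asymp1$ does not depend on $i$.

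\begin{lem}\label{lem:volume}
Under $\Pi_i^*$, we have $|V-c_i\bar V|\le(c_1-c_0)\bar V/4$ with probability tending to one.
\end{lem}

\begin{proof}
Partition $\Sph$ into the $O(h^{-k})$ Voronoi cells of $\mathcal Z_h$. The integral of $J$ over a cell varies in an interval of length $O(h^{k+2})$. Under $\Pi_i$, these integrals can be divided into a bounded number of families, each consisting of independent variables. The H\"older and Hoeffding inequalities give $\E e^{\lambda(V-\E V)}\le\exp(C\lambda^2h^{k+4})$ for all real $\lambda$. Also $d\Pi_i^*/d\Pi_i\le(V/\E V)^n\le\exp(n(V-\E V)/\E V)$. By the Cauchy--Schwarz inequality and $nh^k=1$,
\[
\Pi_i^*\big(|V-\E V|>s\big)\le2\exp\big(Cnh^4-cns^2/h^4\big).
\]
For $s\asymp\eps^2$ this tends to zero by \eqref{orders}.
\end{proof}

\subsection{Close pairs}

Call an ordered pair $(j,l)$, $j\ne l$, \emph{close} if $|x_j-x_l|\le24\eps$. Say that it is \emph{screened} at scale $R\in\cR$ if the closed ball $B(x_j,100R)$ contains at most one direction besides $x_j$ and $x_l$, and if that direction, when present, lies in $B(x_j,R)$. In that case let $\alpha$ be the angle at $x_j$ between the chords to $x_l$ and to the third direction, with $\alpha=\pi/2$ if there is none. Define $\tau_{jl}$ as the largest value of $\sigma(R)\sin\alpha$ over the scales at which the pair is screened, and as $0$ if there is no such scale. It measures how much the slope between $x_j$ and $x_l$ can be changed without disturbing the other heights. Put
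\[
\Gamma=\sum_{(j,l)\text{ close}}\Big[\min\big(1,(\eps/\tau_{jl})^4\big)+h^4\Big].
\]
Let $\cG$ be the set of $(x_1,\dots,x_n)$ such that $\Gamma\le\sqrt{\eta_0}$ and all mutual distances are at least $h\eps$.

\begin{lem}\label{lem:design}
Under either prior, $\P(\cG)\ge1-C\sqrt{\eta_0}-o(1)$.
\end{lem}

\begin{proof}
Condition on $M$, so that the directions are IID with a bounded density. Some distance is below $h\eps$ with probability at most $Cn^2(h\eps)^k=C(\eps/h)^k\to0$.

Condition further on a close pair $x_j,x_l$, and write $\tau=\tau_{jl}$. We claim that
\begin{equation}\label{tail}
\P(\tau<\sigma(R))\le C(R/h)^{2k-1},\qquad R\in\cR .
\end{equation}
We may assume $128R\le h$. Let $\rho_1\le\rho_2$ be the two smallest distances from $x_j$ to the remaining directions. The event $\rho_2\le10^5R$ has probability at most $C(R/h)^{2k}$. Suppose that it fails and that $\tau<\sigma(R)$. Then $\rho_1\le100R$, since otherwise the pair would be screened at scale $R$ with $\alpha=\pi/2$. Let $R'$ be the largest scale with $100R'<\rho_2$. We have $R'\ge128R\ge\rho_1$, so the pair is screened at scale $R'$, and hence $\sin\alpha<2R/\sigma(R')$. Moreover, either $R'=h$ or $\rho_2\le200R'$.

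The points of $\Sph\cap B(x_j,100R)$ with $\sin\alpha\le s\le1$ are covered by $C/s$ balls of radius $CRs$, so they form a set of measure at most $CR^ks^{k-1}$. Using $\sigma(R')\ge h(R'/h)^{1+\beta}$, a union bound shows that the case under consideration has probability at most
\[
C\sum_{R'\in\cR}\Big(\frac Rh\Big)^k\Big(\frac R{\sigma(R')}\Big)^{k-1}\Big(\frac{R'}h\Big)^k
\le C\Big(\frac Rh\Big)^{2k-1}\sum_{R'\in\cR}\Big(\frac{R'}h\Big)^{1-\beta(k-1)} .
\]
The last sum is bounded, which proves \eqref{tail}.

At the smallest scale $\sigma(R)\asymp\eps$, so \eqref{tail} implies
\[
\E\min\big(1,(\eps/\tau)^4\big)\le C\sum_{R\in\cR}\Big(\frac\eps{\sigma(R)}\Big)^4\Big(\frac Rh\Big)^{2k-1}.
\]
For $k\ge3$, use $\sigma(R)\ge R(R/h)^\beta$ to bound the terms by $(\eps/h)^4(R/h)^{2k-5-4\beta}$. For $k=2$, use $\sigma(R)\ge R(\eps/R)^\beta$ to bound them by $(\eps/h)^3(\eps/R)^{1/2}$. In both cases the sum is at most $C(\eps/h)^m$. The expected number of close pairs is at most $Cn^2\eps^k$, and $h^4\le(\eps/h)^m$. Thus $\E\Gamma\le C\eta_0$ by \eqref{eps}, and Markov's inequality concludes.
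\end{proof}

\paragraph{Clusters.}
Fix directions in $\cG$. Every close pair has $\tau_{jl}>0$, because $\Gamma<1$. In each nontrivial connected component of the graph of close pairs, choose one close pair $(j,l)$, a scale $R$ attaining $\tau_{jl}$, and a point $z\in\mathcal Z_R$ within $R$ of $x_j$. The two or three directions in $B(x_j,R)$ form a \emph{cluster}, and $\theta_{R,z}$ is its \emph{private} coefficient. A cluster is at distance more than $99R$ from all other directions, so it contains its component. The directions outside clusters belong to no close pair.

The balls $B(x_j,10R)$ of different clusters are disjoint. Indeed, if two of them met, the cluster with the smaller scale would be contained in the other. Two close pairs within a set of three points share a point, so they would lie in the same component. The private term in \eqref{coarse} is supported in $B(x_j,5R)$, so it affects no direction outside its cluster. It is affine on $B(x_j,2R)$.

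We write $\Hel$ for the Hellinger distance. The following lemma, proved in the Appendix, says that a small and nearly centered shift is felt only at second order.

\begin{lem}\label{lem:shift}
Let $\vartheta$ have density $p$ and let $\xi$ be independent of it. Suppose that $\Delta(\vartheta,\xi)\in\R^{k+2}$ satisfies $|\Delta|\le\eta\le1$, is Lipschitz in $\vartheta$ on the unit ball with constant $\lambda\le1/2$, and has $|\E\Delta(0,\xi)|\le\lambda'$. Then the laws of $\vartheta+\Delta(\vartheta,\xi)$ and $\vartheta$ are at Hellinger distance at most $C(\eta^2+\lambda+\lambda')$.
\end{lem}

\begin{lem}\label{lem:cluster}
Consider a cluster whose chosen pair has $\tau_{jl}=\tau$, and fix all coefficients other than its private one, $\vartheta$. Let $P_i$ be the law of the heights of the cluster when $\vartheta\sim p$ and $\xi=\xi_i$. Then
\[
\Hel^2(P_0,P_1)\le C\big[\min(1,(\eps/\tau)^4)+h^4\big].
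\]
\end{lem}

\begin{proof}
Let $\eta=\eps/\tau$, which we may assume to be small, and write $\sigma=\sigma(R)$, so that $\tau=\sigma\sin\alpha$. Label the chosen pair $x_1,x_2$, and the third direction, if any, $x_3$. Near the cluster the private term is $a+\ip b{x-x_1}$, where $a$ and $b$ are linear in $\vartheta$ and $|a|+|b|\le C\sigma|\vartheta|$. By stationarity, we can replace $\xi$ with $\xi(\cdot-ax_1)$ without changing $P_i$. We claim that, for $x$ in the cluster and every $\vartheta$,
\begin{align}
|u(x)-u(x_1)|&\le C\eps|x-x_1|,\label{u1}\\
\big|\E[u(x)-u(x_1)]\big|&\le Ch\eps|x-x_1|,\label{u2}\\
|\nabla_\vartheta u(x)|&\le C\sigma\eps\,(h\eps+|x-x_1|).\label{u3}
\end{align}

Let $z_0=(1+g(x))x$, and let $v(x)$ be the unique solution of $v=\xi(z_0+vx-ax_1)$. Since $\Phi(z_0+sx)=s(1+O(h^2))$, we have $u(x)=v(x)+O(h^2\eps^2)$. The function $v$ is $C\eps$-Lipschitz, and the law of $v(x)$ does not depend on $x$, by Lemma~\ref{lem:fine}(i). On $\cG$ we have $h^2\eps^2\le h\eps|x-x_1|$ for $x\ne x_1$. This proves \eqref{u1} and \eqref{u2}.

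For \eqref{u3}, let a dot denote differentiation along a unit vector in $\vartheta$. Let $(1+g(x'))x'$ be the point of the coarse graph nearest to $\zeta=(1+y(x))x$, and let $\mathbf n$ be the outer normal there. The two points are $O(\eps^2)$ apart and $\mathbf n=x+O(h)$, so $|x'-x|\le Ch\eps^2$. The derivative of the signed distance at the fixed point $\zeta$ is $-\dot g(x')\ip{x'}{\mathbf n}$. Differentiating the equation $\Phi(\zeta)=\xi(\zeta-ax_1)$ gives
\[
\ip x{\mathbf n-\nabla\xi}\,\dot u(x)=\dot g(x')\ip{x'}{\mathbf n}-\dot g(x)\ip x{\mathbf n}+\ip{\dot g(x)x-\dot ax_1}{\nabla\xi}.
\]
The first difference on the right is $O(\sigma h\eps^2)$, and the last term is $O(\sigma\eps|x-x_1|)$. This proves \eqref{u3}.

Let $U$ be the vector in the span of the chords $x_l-x_1$ such that $\ip U{x_l-x_1}=u(x_l)-u(x_1)$ for every $x_l$ in the cluster. It is a linear function, of norm at most $C/\sin\alpha$, of the difference quotients of $u$ along these chords. Define $\Delta=(\Delta^0,\Delta')$ by
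\[
A\sigma\Delta'=U,\qquad A\sigma R\,\Delta^0=u(x_1)+\ip U{z-x_1}.
\]
Then the heights $y(x_l)$ are exactly the values $g(x_l)$ that one obtains with $\vartheta+\Delta$ in place of $\vartheta$. They are thus a fixed function of $\vartheta+\Delta$.

Note that $\eps^2/(\sigma R)\le2\eta^2$ and $\sigma\le2h$. Hence \eqref{u1} gives $|\Delta|\le C\eta$, and \eqref{u2} gives $|\E\Delta(0,\xi)|\le C(\eta h+\eta^2)$. By \eqref{u3}, the Lipschitz constant of $\Delta$ is at most $C(\eps/\sin\alpha+h\eps^2/R)\le C\eta h$. By Lemma~\ref{lem:shift}, both $P_0$ and $P_1$ are within Hellinger distance $C(\eta^2+\eta h)\le C(\eta^2+h^2)$ of the law of the coarse heights $g(x_l)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower} for $k\ge2$}

Fix directions in $\cG$ and all the coefficients $\theta^\circ$ that are not private. On $\R^n$, define the finite measures
\[
G_i(B)=c_i^{-n}\,\E_i\Big[\prod_jJ(x_j)\,;\ (y(x_j))_j\in B\ \Big|\ \theta^\circ\Big].
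\]
Each $G_i$ is a product, with one factor for each cluster and one for each remaining direction. By Lemma~\ref{lem:one}, the factors of the second kind do not depend on $i$.

The factor of a cluster $I$ carries the weight $\prod_{j\in I}(J(x_j)/c_i)$, in which each term is $1+O(h^2)$. Its total mass is therefore
\[
1+\sum_{j\in I}\E_i\big[J(x_j)/c_i-1\mid\theta^\circ\big]+O(h^4),
\]
and the sum does not depend on $i$, again by Lemma~\ref{lem:one}. Once normalized, this factor is within Hellinger distance $Ch^2$ of the law $P_i$ of Lemma~\ref{lem:cluster}.

It follows that the masses of $G_0$ and $G_1$ have ratio $e^{O(\Gamma)}$, and that their normalized versions are at squared Hellinger distance at most $C\Gamma$. Hence $\|G_0-G_1\|_{\rm TV}\le C\eta_0^{1/4}G_0(\R^n)$. Integrate over $\theta^\circ$ and over the directions in $\cG$. By \eqref{joint}, the laws of the sample under the two priors, conditioned on $\cG$, are at total variation distance at most $C\eta_0^{1/4}$. By Lemma~\ref{lem:design}, we can fix $\eta_0$ so small that the unconditional laws are at distance at most $1/2$.

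By Lemma~\ref{lem:volume}, the volumes under the two priors lie, with probability $1-o(1)$, in two intervals at distance at least $c\eps^2$ from each other. Under one of the priors, any estimator therefore errs by at least $c\eps^2/2$ with probability at least $1/4-o(1)$. Since $\eps^2\asymp n^{-\gamma_k}$, the theorem follows. \qed

\section{Performance analysis for our estimator}\label{sec:upper}

We return to $\eps=n^{-\gamma_k/2}$, which equals $h^{5/4}$ for $k=1$, $h^{7/5}$ for $k=2$, and $h^{(2k+4)/(k+4)}$ for $k\ge3$. In all cases
\begin{equation}\label{small}
h^4+h^2n^{-1/2}\le2\eps^2 .
\end{equation}
We use the following standard consequences of the bound on the reach \cite{Fed,NSW,AL}. They hold for every member of $\cM$, hence for both $M$ and $\hat M$.
\begin{enumerate}
\item[(R1)] The nearest-point projection is smooth and $2$-Lipschitz within distance $r/2$ of $M$.
\item[(R2)] For $x,x'\in M$, $\dist(x'-x,T_xM)\le|x'-x|^2/2r$. The second fundamental form is bounded by $1/r$, and the orthogonal projector onto $T_xM$ is $C$-Lipschitz in $x$.
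\item[(R3)] For a constant $r_0>0$, the map $\exp_x$ is a diffeomorphism on the ball of radius $r_0$, with Jacobian in $[1/2,2]$ and $|\exp_xv-x-v|\le C|v|^2$, and its image contains $M\cap B(x,r_0/2)$. Consequently $\mu(M\cap B(x,t))\asymp t^k$ for $t\le r_0$, and $\mu(M)\asymp1$.
\end{enumerate}

Write $\av$ for the average over $\hat M$, or over its unit tangent bundle. The next lemma, proved in the Appendix, describes the fit. The random factor $K$ accounts for the gaps in the sample, and it is what allows us to avoid logarithms.

\begin{lem}\label{lem:pilot}
There is an event $\mathcal E$, depending on $\cX'$ and of probability at least $1-Ce^{-cn}$, on which the following holds. The projection onto $\hat M$ is a diffeomorphism from $M$ to $\hat M$, with inverse $y\mapsto y+w(y)$ and Jacobian in $[1/2,2]$. There is a function $K$ on $\hat M$, with $1\le K\le1/h$, such that on the geodesic ball of radius $2h$ about any $y$,
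\begin{equation}\label{wbounds}
|w|\le CK(y)^2h^2,\qquad\|dw\|\le CK(y)h,
\end{equation}
and every unit-speed geodesic $\gamma$ in that ball satisfies
\begin{equation}\label{wlip}
|(w\circ\gamma)'(t)-(w\circ\gamma)'(t')|\le C\big(|t-t'|+K(y)^2h^2\big).
\end{equation}
Finally, $\Lambda=\av K^8$ satisfies $\E[\Lambda;\mathcal E]\le C$.
\end{lem}

Since $\hat V$ and $\mu(M)$ are bounded, the complement of $\mathcal E$ contributes $O(e^{-cn})$ to the risk. From now on we condition on $\cX'$ and assume $\mathcal E$. It is enough to bound the conditional risk by $C\Lambda\eps^2$. Note that $W_i=w(Y_i)$.

\subsection{Expansion of the volume}

The tangential part of $dw(v)$ is $-\mathsf A_wv$, where $\mathsf A_w$ is the shape operator of $\hat M$ in the normal direction $w$. The Gram matrix of $y\mapsto y+w(y)$ is thus $I-2\mathsf A_w+dw^\top dw$. By \eqref{wbounds}, the area element of this map is
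\[
\mathcal J=1-\ip Hw+\tfrac12\|dw\|_{\rm HS}^2+O(K^4h^4).
\]
Integrating, we get
\begin{equation}\label{expansion}
\mu(M)=\mu(\hat M)\Big(1-L+\frac k2Q\Big)+O(\Lambda h^4),\qquad L=\av\ip Hw,\quad Q=\av|dw(v)|^2 .
\end{equation}
With respect to the uniform distribution on $\hat M$, the $Y_i$ are IID with density $f=\mathcal J/\av\mathcal J$. This density is bounded, and within geodesic distance $2h$ of any $y$ it satisfies $|f-1|\le Ch^2(K(y)^2+\av K^2)$.

All our estimates are U-statistics of the following form. Let $j\le3$, and let $\lambda$ be a finite measure on $j$-tuples of points of $\hat M$ at mutual geodesic distances at most $h$. Let $\dot\lambda$ be its density with respect to the uniform distribution on $\hat M^j$. Let $T$ be a function of such a tuple and of its residuals. We write $\mathsf U[T,\lambda]$ for the average of $\dot\lambda\,T$ over all ordered $j$-tuples of distinct $Y_i$.

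Put $\Psi=\dot\lambda|T|$. For a set $I$ of coordinates, let $\Psi_I$ be the average of $\Psi$ over the other coordinates. Suppose that every one-point marginal satisfies $\Psi_{\{i\}}\le CK^4h^2$. The bound on $f-1$ then shows that the mean of $\mathsf U[T,\lambda]$ is $\int T\,d\lambda+O(\Lambda h^4)$. By Hoeffding's formula, its variance is at most $C\sum_{I\ne\emptyset}n^{-|I|}\|\Psi_I\|_2^2$. With \eqref{small}, we obtain
\begin{equation}\label{Ustat}
\E\Big|\mathsf U[T,\lambda]-\int T\,d\lambda\Big|\le C\Lambda\eps^2+C\sum_{|I|\ge2}n^{-|I|/2}\|\Psi_I\|_2 .
\end{equation}
The case $j=1$ gives $\E|\hat L-L|\le C\Lambda\eps^2$. In view of \eqref{expansion}, it remains to prove that
\begin{equation}\label{goal}
\E|\hat Q-Q|\le C\Lambda\eps^2 .
\end{equation}

\subsection{Pairs}

For $y,y'\in\hat M$, let $s(y,y')$ be $w(y')-w(y)$ divided by the geodesic distance from $y$ to $y'$. With $(y,v)$ uniform on the unit tangent bundle, set
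\[
q(t)=\av\big|s(y,\exp_y(tv))\big|^2 .
\]

\begin{lem}\label{lem:chords}
For $0<t\le h$ and $0<u<1$,
\[
|q(t)-Q|\le C\Lambda(t^2+h^4),\qquad|q(ut)-q(t)|\le C\Lambda(1-u)(t^2+h^4).
\]
\end{lem}

\begin{proof}
Along a geodesic $\gamma$, the slope $s(\gamma(0),\gamma(t))$ is the mean of $(w\circ\gamma)'$ over $[0,t]$. Its squared norm differs from the mean of $|(w\circ\gamma)'|^2$ by the variance of $(w\circ\gamma)'$, which is at most $C(t^2+K^4h^4)$ by \eqref{wlip}. The geodesic flow preserves the uniform distribution (Liouville's theorem), so the mean of $|(w\circ\gamma)'|^2$ averages to $Q$. This is the first bound.

Let $s_1$ and $s_2$ be the slopes over $[0,ut]$ and $[ut,t]$. The slope over $[0,t]$ is $us_1+(1-u)s_2$, and
\begin{equation}\label{identity}
u|s_1|^2+(1-u)|s_2|^2-|us_1+(1-u)s_2|^2=u(1-u)|s_1-s_2|^2 .
\end{equation}
Averaging and using \eqref{wlip}, we find $uq(ut)+(1-u)q((1-u)t)-q(t)=O(\Lambda(1-u)(t^2+h^4))$. By the first bound, we may replace $q((1-u)t)$ with $q(ut)$ in this relation.
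\end{proof}

Let $\nu$ be a measure on $[t_0/3,t_0]$, $t_0\le h$, with density at most $C/t_0$. Let $\lambda_\nu$ be the measure induced on pairs $(y,\exp_y(tv))$ by a uniform $(y,v)$ and $t\sim\nu$. By (R3), $\dot\lambda_\nu\le Ct_0^{-k}$. For $T=|s|^2$ we have $T\le CK^2h^2$, where $K$ may be evaluated at either point. So \eqref{Ustat} applies and yields
\begin{equation}\label{pairs}
\E\Big|\mathsf U[|s|^2,\lambda_\nu]-\int q\,d\nu\Big|\le C\Lambda\big(\eps^2+h^2n^{-1}t_0^{-k/2}\big).
\end{equation}

For $k\ge3$, we define
\begin{equation}\label{Qhat3}
\hat Q=\mathsf U[|s|^2,\lambda_\nu],\qquad\nu\text{ the uniform distribution on }[\eps/2,\eps].
\end{equation}
Here $h^2n^{-1}\eps^{-k/2}=\eps^2$, so \eqref{goal} follows from \eqref{pairs} and Lemma~\ref{lem:chords}.

\subsection{Triples}

Now let $k\le2$. The right side of \eqref{identity} is of order $t^2$, whereas each term on the left is of order $h^2$. We can therefore estimate the increments of $q$ from one scale to the next with little noise, and add them up. On a surface, exactly aligned triples do not occur, so we allow a small angle. For $t\in[\eps,h]$, let
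\[
\phi_t=\frac\eps h\,\min\Big(\frac t\eps,\frac ht\Big)^{1/2}.
\]
This choice satisfies
\begin{equation}\label{phi}
t\le\phi_t\le\frac th,\qquad\int_\eps^ht^2\phi_t^2\,\frac{dt}t\le\eps^2,\qquad\int_\eps^h\frac1{\phi_t}\,\frac{dt}t\le\frac{4h}\eps .
\end{equation}

Define a measure $\lambda$ on triples as follows. Take $y_2$ uniform on $\hat M$, with a uniform orthonormal frame $(v,v^\perp)$ of its tangent space. Take $t$ according to the measure $dt/t$ on $[\eps,h]$, $u$ uniform on $[1/3,2/3]$, and $\phi$ uniform on $[-\phi_t,\phi_t]$. When $k=1$, take $\phi=0$ and omit $v^\perp$. Set
\[
v_\phi=\cos\phi\;v+\sin\phi\;v^\perp,\qquad y_1=\exp_{y_2}(-ut\,v),\qquad y_3=\exp_{y_2}((1-u)t\,v_\phi).
\]
Let $\tilde t=t\,|uv+(1-u)v_\phi|$, so that $0\le1-\tilde t^2/t^2\le\phi^2/4$. The triple determines $t$, $u$ and $\tilde t$, and we put
\[
T=u|s(y_1,y_2)|^2+(1-u)|s(y_2,y_3)|^2-|w(y_3)-w(y_1)|^2/\tilde t^2 .
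\]
Finally, with $\E_u$ denoting the average over $u$, let
\[
\nu(dt)=\E_u\big[2u\,\mathbf 1\{uh\le t\le h\}\big]\frac{dt}t,\qquad\kappa=\E_u[2u\log(1/u)].
\]
Our estimate for $k\le2$ is
\begin{equation}\label{Qhat2}
\hat Q=\kappa^{-1}\big(\mathsf U[T,\lambda]+\mathsf U[|s|^2,\lambda_\nu]\big).
\end{equation}

\paragraph{Bias.}
Fix $(t,u,\phi)$ and average over the frame. The first two terms of $T$ give $uq(ut)$ and $(1-u)q((1-u)t)$.

For the third, transport the frame in parallel to $y_1$. By Liouville's theorem, it remains uniformly distributed. Let $y_3'$ be the image under $\exp_{y_1}$ of the transport of $t(uv+(1-u)v_\phi)$. This vector has length $\tilde t$ and a uniform direction. By (R2) and (R3), $|y_3-y_3'|\le Ct^2$, so $|w(y_3)-w(y_3')|\le CKht^2$. The third term therefore averages to $q(\tilde t)+O(\Lambda h^2t)$. By Lemma~\ref{lem:chords}, $q(\tilde t)=q(t)+O(\Lambda\phi_t^2t^2)$.

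We now integrate, using \eqref{phi}, the inequality $h^3\le\eps^2$, and the symmetry $u\leftrightarrow1-u$. Since $\E_u[2u]=1$, the integrals telescope:
\begin{align*}
\int T\,d\lambda&=\int_\eps^h\E_u\big[2u\,q(ut)-q(t)\big]\frac{dt}t+O(\Lambda\eps^2)\\
&=\E_u\Big[2u\int_{u\eps}^\eps q(t)\frac{dt}t\Big]-\int q\,d\nu+O(\Lambda\eps^2).
\end{align*}
By Lemma~\ref{lem:chords}, the first term on the last line is $\kappa Q+O(\Lambda\eps^2)$. Thus
\begin{equation}\label{bias}
\int T\,d\lambda+\int q\,d\nu=\kappa Q+O(\Lambda\eps^2).
\end{equation}

\paragraph{Fluctuations.}
By \eqref{identity},
\[
T=u(1-u)|s(y_1,y_2)-s(y_2,y_3)|^2-(1-\tilde t^2/t^2)\,|w(y_3)-w(y_1)|^2/\tilde t^2 .
\]
By \eqref{wlip}, the two slopes are within $C(t+K^2h^2)$ of $dw_{y_2}(v)$ and $dw_{y_2}(v_\phi)$, respectively. These two vectors differ by at most $CKh\phi_t$. As $h^2\le t$ and $h\phi_t\le t$, we conclude that $|T|\le CK^4t^2$, where $K$ may be evaluated at any of the three points.

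Polar coordinates at $y_2$ show that $\dot\lambda\le Ct^{-2k}\phi_t^{1-k}$. Given two of the points, $t$ is comparable to their distance, and the third point lies within $C(t\phi_t+t^2)\le Ct\phi_t$ of a segment of length $O(t)$. It is thus confined to a set of measure at most $Ct^k\phi_t^{k-1}$. Hence the two-point marginals of $\Psi$ are at most $CK^4t^{2-k}$, and the one-point marginals are at most $CK^4h^2$. For $|I|=2$ we get
\[
n^{-2}\|\Psi_I\|_2^2\le C\Lambda h^{4-k}n^{-2}=C\Lambda h^4/n .
\]
For the full kernel,
\[
n^{-3}\|\Psi\|_2^2=n^{-3}\int T^2\dot\lambda\,d\lambda\le C\Lambda h^{3k}\int_\eps^ht^{4-2k}\phi_t^{1-k}\frac{dt}t\le
\begin{cases}C\Lambda h^5,&k=1,\\ C\Lambda h^7/\eps,&k=2.\end{cases}
\]
In both cases this is $C\Lambda\eps^4$. By \eqref{Ustat}, $\E|\mathsf U[T,\lambda]-\int T\,d\lambda|\le C\Lambda\eps^2$. By \eqref{pairs} with $t_0=h$, the pair statistic in \eqref{Qhat2} obeys the same bound. Together with \eqref{bias}, this gives \eqref{goal} and completes the proof of Theorem~\ref{thm:upper}. \qed

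\section{Unknown sampling density}\label{sec:density}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The proof of Lemma~\ref{lem:pilot} uses only a lower bound on the sampling density. The upper bound therefore follows from \eqref{expansion}, in which $L$ and $Q$ are $O(\Lambda h^2)$.

For the lower bound, fix an integer $\mathsf m\ge1$ and distinct numbers $a_0,\dots,a_{\mathsf m}\in[1,b]$. A Vandermonde matrix is invertible, so there are reals $s_l$ with $\sum_ls_l=1$ and $\sum_ls_la_l^j=0$ for $1\le j\le\mathsf m$. For a small $\kappa>0$, define two distributions on $\{0,1\}\times\{a_0,\dots,a_{\mathsf m}\}$ by
\[
\pi_\pm(\omega,a_l)=\frac1{2(\mathsf m+1)}\pm\kappa(2\omega-1)s_l .
\]
They give probabilities $1/2\pm\kappa$ to $\omega=1$. However, for each value of $\omega$, they have the same moments in $a$ of orders $1,\dots,\mathsf m$.

Use the family of Section~\ref{sec:curves} with $N=\lceil n^{1+2/\mathsf m}\rceil$ caps, and draw an independent label $(\omega,a)$ from $\pi_\pm$ for each cap. Let $f$ be proportional to $a$ on the part of $M$ above that cap, and to $1$ outside the caps. Let $Z\asymp1$ be the normalizing constant, and tilt the prior by $Z^n$.

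As in \eqref{joint}, the law of the sample is then proportional to a product over the caps. An empty cap contributes $1$. A cap with $j\ge1$ points involves $\pi_\pm$ only through its moments of order $j$. The two laws of the sample therefore coincide conditionally on the event that no cap has more than $\mathsf m$ points. Under either prior, this event fails with probability at most $N(Cn/N)^{\mathsf m+1}\to0$.

Before tilting, the average of the $\omega_i$ is within $\kappa/2$ of $1/2\pm\kappa$ except with probability $2e^{-cN}$. Tilting multiplies probabilities by at most $C^n$, and $N/n\to\infty$, so the exception remains negligible. By \eqref{caps}, the volumes under the two priors are separated by $cN^{-2/k}$. The minimax risk is thus at least $cn^{-(2/k)(1+2/\mathsf m)}$, and $\mathsf m$ is arbitrary.
\end{proof}

\section{Discussion}\label{sec:discussion}

\noindent{\em Choice of parameters.}
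The scales $h$ and $\eps$ depend only on $n$ and $k$. The fit $\hat M$ requires knowing $r$ and $\delta$, and it is defined by a search over $\cM$. We make no claim about computation and report no experiments. The analysis uses the fit only through (R1)--(R3) and Lemma~\ref{lem:pilot}, so a practical reconstruction with those properties would achieve the same rate.

\medskip\noindent{\em Extensions.}
Theorems~\ref{thm:upper} and~\ref{thm:density} cover the two extremes of a constant density and a merely bounded one. We do not know how much smoothness of an unknown density is needed to recover the rate $n^{-\gamma_k}$. Smoother manifolds and noisy observations are also left open. Since our estimator differences the residuals of very close points, it should be sensitive to noise.

\medskip\noindent{\em Manifolds with boundary.}
A manifold with boundary presents both the difficulty studied here and the one studied in \cite{APR}, whose exponent in dimension $k$ is $(k+3)/(2k+2)$. That exponent is smaller than $\gamma_k$ for $k\le4$ and larger for $k\ge5$. We conjecture that the smaller of the two gives the minimax rate.

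\appendix
\section{Appendix: additional proofs}

\subsection{Proof of Lemma~\ref{lem:fine}}

Take a Poisson process of unit intensity on $\R^{k+1}$, and keep the points $\zeta$ that have no other point within distance $2$ (Mat\'ern's hard-core process). Give them IID marks $a_\zeta\in[0,1]$, with a law $\nu_i$ to be chosen. Let $\psi$ be a smooth radial function with values in $[0,1]$, supported in the unit ball and equal to $1$ on the concentric ball with $9/10$ of its volume. With $\ell_0=2\eps$ and $\ell_1=\eps$, set
\[
\xi_i(z)=A\eps^2\sum_\zeta a_\zeta\,\psi(z/\ell_i-\zeta).
\]
The bumps do not overlap, and $\xi_i(z)$ depends only on the marked points within distance $3$ of $z/\ell_i$. This gives (i) and (ii).

The origin is covered by one of the unit balls with some probability $\varkappa>0$. Given that it is, its position $Y$ relative to the center is uniform in the unit ball. Define kernels on $[0,1]$ by
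\[
\mathsf P(a,B)=\P(a\psi(Y)\in B),\qquad
\mathsf P_i(a,B)=\E\big[|e-A\eps^2\ell_i^{-1}a\nabla\psi(Y)|\,;\ a\psi(Y)\in B\big].
\]
The measure in (iii), written for $\xi_i(0)/(A\eps^2)$, is $(1-\varkappa)\delta_0+\varkappa\,\nu_i\mathsf P_i$, where $\delta_a$ is the point mass at $a$.

Given $|Y|$, the direction of $\nabla\psi(Y)$ is uniform. For a vector $v$ of fixed small length and uniform direction,
\[
1\le\E|e-v|=1+\frac k{2(k+1)}|v|^2+O(|v|^4).
\]
Hence $\mathsf P\le\mathsf P_i\le(1+C\eps^2)\mathsf P$, and $\mathsf P_i(a,[0,1])=1+\kappa a^2\eps^4/\ell_i^2+O(\eps^4)$ for a constant $\kappa>0$.

We can write $\mathsf P=0.9\,I+0.1\,\mathsf P'$ for a Markov kernel $\mathsf P'$. The probability measure $\nu=\sum_{j\ge0}2^{-j-1}\delta_1(\mathsf P')^j$ satisfies $\nu\mathsf P'\le2\nu$. Consider the Banach space of signed measures $f\nu$, normed by $\|f\|_{L^\infty(\nu)}$. On it, $\mathsf P'$ has norm at most $2$, so $\mathsf P$ has an inverse of norm at most $1/0.7$. Also $\|\mathsf P_i-\mathsf P\|\le C\eps^2$. The equation
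\[
\nu_i'\mathsf P_i=\nu\mathsf P
\]
therefore has a solution $\nu_i'=(1+O(\eps^2))\nu$, which is a positive measure. Comparing total masses, we see that $d_i=1-\nu_i'([0,1])$ satisfies
\[
d_i=\kappa\frac{\eps^4}{\ell_i^2}\int a^2\,d\nu+O(\eps^4),\qquad\text{with}\quad\int a^2\,d\nu\ge\tfrac12 .
\]
Put $c_i=1/(1-\varkappa d_i)$, which has the required size, and
\[
\nu_i=c_i\nu_i'+(c_i-1)\frac{1-\varkappa}\varkappa\,\delta_0 .
\]
This is a probability measure. Since $\delta_0\mathsf P_i=\delta_0$,
\[
(1-\varkappa)\delta_0+\varkappa\,\nu_i\mathsf P_i=c_i\big[(1-\varkappa)\delta_0+\varkappa\,\nu\mathsf P\big],
\]
which is (iii). \qed

\subsection{Proof of Lemma~\ref{lem:shift}}

Extend $\Delta$ to all $\vartheta\in\R^{k+2}$ by composing it with the projection onto the unit ball. For fixed $\xi$, the map $\vartheta\mapsto\vartheta+\Delta$ is then a bi-Lipschitz bijection with Jacobian $1+O(\lambda)$. The image of $p$ under this map has density $p(t-\Delta^*)(1+O(\lambda))$ at $t$, where $|\Delta^*|\le\eta$ and $|\Delta^*-\Delta(0,\xi)|\le\lambda$.

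Let $\psi(t)=(1-|t|^2)_+$, so that $p$ is a constant multiple of $\psi^4$. On $B(t,\eta)$, the function $p$ and its first two derivatives are at most $C(\psi(t)+\eta)^2$. Expand $p$ to second order and average over $\xi$. With $\kappa=\eta^2+\lambda+\lambda'$, the density $\bar p$ of $\vartheta+\Delta$ satisfies
\[
|\bar p-p|\le C\kappa(\psi+\eta)^2 .
\]
Where $\psi\ge\eta$, we get $|\sqrt{\bar p}-\sqrt p|\le|\bar p-p|/\sqrt p\le C\kappa$. Elsewhere, $|\sqrt{\bar p}-\sqrt p|\le|\bar p-p|^{1/2}\le C\sqrt\kappa\,\eta\le C\kappa$. Both densities vanish outside $B(0,2)$, and the lemma follows. \qed

\subsection{Proof of Lemma~\ref{lem:pilot}}

For $x\in M$, let $\rho(x)$ be the smallest $\rho\in\{2^jh:j\ge3\}$ such that every point of $M\cap B(x,\rho)$ is within $\rho/10$ of $\cX'$. Let $\rho_0$ be a small constant, and let $\mathcal E$ be the event that every point of $M$ is within $\rho_0/20$ of $\cX'$. On $\mathcal E$ we have $\rho\le\rho_0$ everywhere. By (R3) and a covering with a bounded number of balls, $\P(\mathcal E)\ge1-Ce^{-cn}$ and $\P(\rho(x)>2^jh;\,\mathcal E)\le C\exp(-c2^{jk})$. Hence
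\begin{equation}\label{moment}
\E\Big[\int_M(\rho/h)^8\,d\mu\,;\ \mathcal E\Big]\le C .
\end{equation}

Assume $\mathcal E$, fix $x\in M$, and write $\rho=\rho(x)$. Take $x_0\in\cX'$ within $\rho/10$ of $x$. Let $y_0$ be its projection on $\hat M$, and let $\mathsf N$ be the projector onto the normal space of $\hat M$ at $y_0$. Let $\omega$ be the norm of $\mathsf N$ on $T_{x_0}M$, attained at a unit vector $v$. Some $x_1\in\cX'$ is within $\rho/10$ of $\exp_{x_0}(\rho v/2)$. The component of $x_1-x_0$ in $T_{x_0}M$ is then within $\rho/4$ of $\rho v/2$, and the other component is $O(\rho^2)$. Both $x_0$ and $x_1$ are within $h^2$ of $\hat M$, so (R2) for $\hat M$ gives $|\mathsf N(x_1-x_0)|\le C\rho^2$. Therefore $\omega\rho/2\le\omega\rho/4+C\rho^2$, that is, $\omega\le C\rho$.

Now let $x'\in M\cap B(x,\rho)$. By (R2), $x'-y_0$ is within $C\rho^2$ of $T_{y_0}\hat M$, so $\dist(x',\hat M)\le C\rho^2$ by (R3). By (R1) and (R2), the angle between $T_{x'}M$ and the tangent space of $\hat M$ at the projection of $x'$ is at most $C\rho$.

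At a point $y+w$ with $w$ normal to $\hat M$ at $y$, the differential of the projection is $(I-\mathsf A_w)^{-1}$ composed with the tangent projector. So if $\rho_0$ is small, the projection $M\to\hat M$ is a local diffeomorphism with Jacobian in $[1/2,2]$. It is onto, because $M$ is compact and $\hat M$ is connected. It is also injective. Indeed, two points with the same projection would be joined by a chord of length $O(\rho_0^2)$ normal to $\hat M$. By (R2) this chord would be nearly tangent to $M$, contradicting the bound on the angle. This defines $w$.

For $v\in T_y\hat M$, the vector $v+dw(v)$ is tangent to $M$, and its component in $T_y\hat M$ is $v+O(|w||v|)$. Let $\mathsf G_y$ be the linear map from the tangent space to the normal space at $y$ whose graph is the tangent space of $M$ at $y+w(y)$. Then
\[
dw(v)=\mathsf G_yv+O(|w||v|).
\]
In particular $\|dw\|\le1$, so $y\mapsto y+w(y)$ sends a geodesic ball of radius $2h$ into a Euclidean ball of radius $4h$. Setting $K(y)=\rho(y+w(y))/h$, we obtain \eqref{wbounds} from the bounds on distance and angle.

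Extended by zero on the normal space, $\mathsf G_y$ is a smooth function of the two tangent projectors, so it is $C$-Lipschitz in $y$ by (R2). Geodesics satisfy $|\gamma''|\le1/r$, and \eqref{wlip} follows. Finally, \eqref{moment} and the bound on the Jacobian give $\E[\Lambda;\mathcal E]\le C$. \qed

\end{document}
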